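\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\sx}{\mathsf s_1}
\newcommand{\sz}{\mathsf s_3}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Universality of the near-critical Ising model\\ on doubly periodic planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
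We prove that all ferromagnetic Ising models on doubly periodic planar graphs have the same near-critical scaling limit. As the temperature approaches its critical value from either side, the $n$-point spin correlations converge to the scaling functions of the square lattice, after a linear change of coordinates and a normalization of each spin. The proof writes the fourth power of a correlation as the Szeg\H{o}--Widom constant of a matrix valued symbol, which we analyze through a Riemann--Hilbert problem.

As consequences we obtain the universality of the susceptibility amplitude ratio and of the equation of state in a magnetic field. For these models this confirms the lattice-lattice scaling hypothesis of Betts, Guttmann and Joyce.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the Ising model on an arbitrary doubly periodic planar graph, at temperatures close to the critical one. We show that its spin correlations, its susceptibility and its equation of state are governed by functions that do not depend on the graph or on the coupling constants.

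On the square lattice the near-critical regime is classical. Wu, McCoy, Tracy and Barouch \cite{WMTB} expressed the scaled two-point function through a Painlev\'e III transcendent. The $n$-point functions were described by Sato, Miwa and Jimbo \cite{SMJ}, and their convergence was proved by Palmer and Tracy \cite{PT}. Park \cite{Pa} treated bounded domains, and Camia, Garban and Newman \cite{CGN} constructed the limit in a small magnetic field at the critical temperature.

It has long been expected that the choice of lattice does not matter. Widom's scaling hypothesis \cite{WiB} says that the equation of state is asymptotically homogeneous. Betts, Guttmann and Joyce \cite{BGJ} postulated in 1971 that it is the same on all lattices up to scale factors. Susceptibility amplitudes of other lattices have been computed under this assumption \cite{Gu}, and it has been tested numerically to high precision on the square and triangular lattices \cite{MDBB}.

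Rigorous results beyond the regular lattices are recent. Chelkak, Izyurov and Mahfouf \cite{CIM} proved universality of near-critical spin correlations for Baxter's Z-invariant weights on isoradial graphs. They treat two spins on both sides of the critical point, and any number of spins on the ordered side. Their proof uses explicit discrete exponentials that are special to these weights. For general periodic couplings, the critical point was located by Li \cite{Li} and by Cimasoni and Duminil-Copin \cite{CD}. Using Chelkak's s-embeddings \cite{Ch}, Mahfouf proved universality of the spin correlations \emph{at} the critical point \cite{Ma1}, and showed that the near-critical \emph{exponents} are those of the square lattice \cite{Ma2}. As far as we know, the near-critical scaling functions, the amplitude ratio and the equation of state have remained open in this generality. We treat all three.

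Our starting point goes back to Montroll, Potts and Ward \cite{MPW}. In Section~\ref{sec:KW} we attach a periodic path to each spin, and find that the fourth power of any spin correlation is the limit of a block Toeplitz determinant. Section~\ref{sec:comp} gives a formula that compares such limits for two symbols.

The symbol is not explicit, since it comes from a spectral curve of arbitrary genus. However, for a single spin it is an involution, and only two of its branch points approach the unit circle. In Section~\ref{sec:RH} we split off the corresponding $2\times2$ block and solve the Riemann--Hilbert (RH) problem exactly near these two points. The remaining problem is regular at the critical temperature, and its solvability follows from correlation inequalities. Passing to the spectral decomposition of a matrix symbol in a RH problem is a known device, see \cite{IJK,DK}, as is the use of local solutions \cite{DZ}. A scalar symbol with two colliding branch points was analyzed in \cite{CIK}. The scaling limits are taken in Section~\ref{sec:asymp}.

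\section{Statement of results}

\subsection{Definition of the model}

Let $G$ be a connected graph with vertex set $V$, embedded in the plane with bounded faces. We assume that $G$ is invariant under translation by $\Z^2$, with finitely many orbits of vertices and edges. The edges carry periodic couplings $J_{vv'}>0$. For $\beta>0$ and $h\ge0$ we write $\av{\cdot}_{\beta,h}$ for the infinite volume state with plus boundary conditions and weight
\[
\exp\Big(\beta\sum_{vv'}J_{vv'}\sigma_v\sigma_{v'}+h\sum_v\sigma_v\Big),\qquad \sigma_v=\pm1 .
\]
We omit $h$ when it is zero. Let $\beta_c$ be the critical inverse temperature and put
\[
t=\beta-\beta_c .
\]
Thus $t>0$ is the ordered phase. A superscript $\pm$ refers to the sign of $t$.

\subsection{Spin correlations}

\begin{theorem}\label{thm:spin}
There are continuous functions $F_n^\pm$ of $n$ distinct points of $\R^2$, invariant under isometries and with $F_1^+=1$, for which the following holds. For every $(G,J)$ there are $L\in GL_2(\R)$ and a periodic function $c:V\to(0,\infty)$ such that
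\begin{equation}\label{eq:main}
\frac{\av{\sigma_{v_1}\cdots\sigma_{v_n}}_{\beta_c+t}}{c(v_1)\cdots c(v_n)\,|t|^{n/8}}\longrightarrow F_n^\pm(\xi_1,\dots,\xi_n)
\end{equation}
whenever $t\to0\pm$ and $|t|Lv_j\to\xi_j$ with distinct $\xi_1,\dots,\xi_n$.
\end{theorem}

The same $L$ and $c$ serve on both sides of $\beta_c$. The matrix $L$ is computed from the Hessian of a finite determinant, see \eqref{eq:hess}. We prove Theorem~\ref{thm:spin} in Section~\ref{sec:pfspin}.

\begin{remark}
For the square lattice with $J=1$ one has $L=4I$, and so $F_n^\pm$ are the scaling functions of \cite{PT,SMJ,WMTB}. In particular, with $s=|\xi_1-\xi_2|$,
\begin{equation}\label{eq:PIII}
F_2^+=\cosh\frac{\psi(s)}2\,\exp\Big(\frac14\int_s^\infty x\big(\sinh^2\psi-\psi'^2\big)\,dx\Big),\qquad
F_2^-=F_2^+\tanh\frac{\psi(s)}2 .
\end{equation}
Here $\psi$ is the solution of $\psi''+\psi'/s=\frac12\sinh2\psi$ with $\psi(s)\sim\frac2\pi K_0(s)$ as $s\to\infty$, and $\psi(s)\to\infty$ as $s\to0$, see \cite{WMTB,MTW}. By Theorem~\ref{thm:spin} this Painlev\'e III formula is valid on every doubly periodic planar graph.
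\end{remark}

\subsection{Susceptibility}

We write $\av{\sigma_v;\sigma_{v'}}$ for the covariance, and put
\[
\chi(\beta)=\sum_{v\in V/\Z^2}\ \sum_{v'\in V}\av{\sigma_v;\sigma_{v'}}_\beta,\qquad \bar c=\sum_{v\in V/\Z^2}c(v).
\]

\begin{theorem}\label{thm:chi}
Let $I^+=\int_{\R^2}(F_2^+(0,\xi)-1)\,d\xi$ and $I^-=\int_{\R^2}F_2^-(0,\xi)\,d\xi$. For every $(G,J)$,
\[
\chi(\beta_c+t)=\frac{\bar c^{\,2}}{|\det L|}\,I^\pm\,|t|^{-7/4}\,(1+o(1))\qquad\text{as }t\to0\pm .
\]
In particular, $\chi(\beta_c-t)/\chi(\beta_c+t)$ tends to the lattice independent limit $I^-/I^+$ as $t\to0+$.
\end{theorem}

The value $I^-/I^+=37.69\ldots$ is known from the square lattice \cite{WMTB}. The proof is in Section~\ref{sec:pfchi}.

\subsection{Equation of state}

Let $M(\beta,h)=\sum_{v\in V/\Z^2}\av{\sigma_v}_{\beta,h}$ be the magnetization of a fundamental domain.

\begin{theorem}\label{thm:eos}
There is a continuous nondecreasing function $\cM:\R\to(0,\infty)$ such that, for every $(G,J)$,
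\[
M(\beta_c+t,h)=\bar c\;\varepsilon^{1/8}\,\cM(t/\varepsilon)\,(1+o(1)),\qquad
\varepsilon=\Big(\frac{\bar c\,h}{|\det L|}\Big)^{8/15},
\]
as $(t,h)\to(0,0)$ in any manner with $h>0$.
\end{theorem}

The proof is in Section~\ref{sec:pfeos}.

\begin{remark}
The model enters Theorems~\ref{thm:chi} and \ref{thm:eos} only through the two numbers $\bar c$ and $|\det L|$, as predicted in \cite{BGJ}. We construct $\cM$ from the functions $F_n^\pm$, but we do not obtain a closed formula for it.
\end{remark}

\section{Kac--Ward matrices and block Toeplitz determinants}\label{sec:KW}

Throughout, $C$ and $c_0$ are positive constants that may change from line to line, and $O_j$ denotes analytic terms of order at least $j$ at the origin. We freely use the Griffiths inequalities, the mixing of the plus state, and uniqueness of the Gibbs state for $h>0$, see \cite{FV}.

\subsection{The Kac--Ward matrix}

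We first make two reductions. Suppose that removing a vertex $v'$ cuts off a finite piece of $G$. At $h=0$ the products $\sigma_v\sigma_{v'}$, with $v$ in the piece, are independent of the spins outside it. Hence it is enough to prove Theorem~\ref{thm:spin} and Lemma~\ref{lem:decay} below for the graph with all maximal such pieces deleted: we keep $L$ and set $c(v)=c(v')\av{\sigma_v\sigma_{v'}}_{\beta_c}$. The other theorems are deduced from these two statements. So we assume that $G$ has no cut vertex.

Next, replacing an edge by parallel edges with the same total coupling subdivides the dual edge. So we may assume that the dual graph $G^*$ is drawn periodically with straight edges. These edges get the weights $e^{-2\beta J}$.

We now recall what we need from \cite[Section 1]{CCK}. Call the oriented edges of $G^*$ \emph{terminals}, and let $\bar e$ be the reversal of $e$. The Kac--Ward matrix has a real antisymmetric form $K$, indexed by terminals, which is periodic and analytic in $\beta$. It is the sum of a matrix that only connects terminals with a common origin, and a matrix $\cJ$ whose only nonzero entries are $\cJ(e,\bar e)=\pm1$. We have $\cJ^2=-I$.

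For a set $\cE$ of edges of $G$, let $\cJ_\cE$ be the part of $\cJ$ on the terminals that cross $\cE$. For finite $\cE$ put $\sigma_\cE=\prod_{vv'\in\cE}\sigma_v\sigma_{v'}$. On a finite simply connected piece of $G^*$, with plus boundary conditions, \cite[Proposition 1.3 and Theorem 1.2]{CCK} state that
\begin{equation}\label{eq:CCK}
\av{\sigma_\cE}^2=\frac{\det(K-2\cJ_\cE)}{\det K},\qquad
K^{-1}(e,e')=\frac{\sum_{\mathsf p}\operatorname{sign}(\mathsf p)\operatorname{weight}(\mathsf p)}{\sum_{\mathsf q}\operatorname{weight}(\mathsf q)} .
\end{equation}
Here $\mathsf q$ runs over the even subgraphs of $G^*$, that is, the domain wall configurations. The configurations $\mathsf p$ consist of half-edges. They have odd degree exactly at the midpoints of $e$ and $e'$ (nowhere if $e'=\bar e$), and satisfy a local condition there. Up to a constant, $\operatorname{sign}(\mathsf p)=\pm1$ equals $\exp(-\frac i2\operatorname{wind})$. The winding is that of the path from $e$ to $e'$ when $\mathsf p$ is resolved into a path and loops without crossings.

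Comparison with the high temperature expansion of a two-point function shows that $|K^{-1}(e,e')|\le1$ in every finite volume.

\subsection{The critical point}

For $k=(\theta,\eta)$ let $K(k,t)$ be the finite matrix by which $K$ acts on functions with $\Psi(e+n)=e^{-ik\cdot n}\Psi(e)$, $n\in\Z^2$. Then $K(-k,t)^T=-K(k,t)$, and the Kac--Ward determinant $P(k,t)=\det K(k,t)$ is even in $k$. We use the following results of \cite[Theorems 1.1, 3.1, Proposition 2.1, Corollary 3.3, Lemma 4.2]{CD}.
\begin{itemize}
\item $P(k,t)>0$ for real $k\notin2\pi\Z^2$.
\item In the variables $e^{i\theta},e^{i\eta}$ the curve $P=0$ is a Harnack curve. Its singular points are therefore ordinary nodes \cite{KO,MR}.
\item $P(0,t)$ is a positive analytic function times $\mathcal Z^2$. Here $\mathcal Z$ is a polynomial that is affine in each of the variables $\tanh\beta J_{vv'}$, one for each orbit of edges. For all periodic positive couplings, $\mathcal Z$ has the sign of $\beta_c-\beta$.
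\end{itemize}
We write $\sx=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\sz=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$.

\begin{proposition}\label{prop:node}
The kernel of $K(0,0)$ has dimension two. It has a complex basis, forming the columns of a matrix $U$, such that the linear part of $U^TK(k,t)U$ is
\begin{equation}\label{eq:K1}
K_1=\begin{pmatrix}-i(\eta-\lambda\theta)&\mu t+i\nu\theta\\-\mu t+i\nu\theta&i(\eta-\lambda\theta)\end{pmatrix},\qquad \lambda\in\R,\quad\mu,\nu>0 .
\end{equation}
For some constant $P_0\ne0$ we have $P=P_0\det K_1+O_3$ and $\adj K=P_0\,U(\adj K_1)U^T+O_2$.
\end{proposition}

\begin{proof}
By the Griffiths inequalities, $\mathcal Z$ cannot pass from a negative to a positive value when one variable increases. Expand $\mathcal Z$ at the critical point, take a nonzero monomial of least degree, and keep the variables that do not occur in it at their critical values. Then $\mathcal Z$ equals this monomial. If its degree were at least two, the forbidden sign change would occur. So the linear part is nonzero, and for the same reason its coefficients are nonpositive. Hence $d\mathcal Z/d\beta<0$ at $\beta_c$, and $P(0,t)$ vanishes to order exactly two. Since $K(0,0)$ is antisymmetric of even size, its kernel has dimension two. The expansions of $P$ and $\adj K$ follow, for any basis $U$, by taking a Schur complement.

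The function $P(k,0)\ge0$ vanishes at $k=0$, which is thus a node with positive definite Hessian. As $P$ is even in $k$, its quadratic part is a multiple of $(\eta-\lambda\theta)^2+\nu^2\theta^2+\mu^2t^2$ with $\mu,\nu>0$.

In $K_1$ the coefficient of $t$ is antisymmetric, and those of $\theta$ and $\eta$ are symmetric. The last one is invertible, so we can choose $U$ to make it $-i\sz$. The coefficient of $\theta$ is then $i(\lambda\sz+\mathsf s)$, where $\sz\mathsf s$ has eigenvalues $\pm i\nu$. Its eigenvectors are orthogonal for the form $\sz$, so an isometry of this form brings $\mathsf s$ to $\nu\sx$. Changing the sign of one eigenvector, if necessary, fixes the sign of the coefficient of $t$.
\end{proof}

We define $L$, up to an orthogonal factor on the left, by
\begin{equation}\label{eq:hess}
P(k,t)=\text{const}\cdot\big(t^2+|L^{-T}k|^2\big)+O_3,\qquad\text{that is,}\qquad
|L(x,y)|=\frac\mu\nu\,\big|(x+\lambda y,\nu y)\big| .
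\end{equation}
This Euclidean structure does not depend on the basis of $\Z^2$. By the product formula \cite[Lemma 4.1]{CD} it is also unchanged when we enlarge the fundamental domain.

For $t\ne0$ the determinant $P$ has no real zeros. So $K$ is invertible on $\ell^\infty$, and $K^{-1}$ decays exponentially. The finite volume inverses have bounded entries, and hence converge entrywise to $K^{-1}$. From \eqref{eq:CCK} we get
\begin{equation}\label{eq:Gamma}
\av{\sigma_\cE}^2=\det\Gamma_\cE,\qquad \Gamma=\cJ+2K^{-1},
\end{equation}
where $\Gamma_\cE$ is the restriction to the terminals that cross $\cE$.

\subsection{Strings and their symbols}

A \emph{string} is a doubly infinite simple path in $G$ that is invariant under translation by $(1,0)$. After enlarging the fundamental domain, every vertex lies on a string. Indeed, the faces of $G$ are bounded by simple cycles. For a large period the same is true on the cylinder $G/\Z(1,0)$, which therefore has no cut vertex. By Menger's theorem, a vertex outside a given noncontractible simple cycle is joined to it by two disjoint paths. One of the two cycles so formed is noncontractible, and it lifts to a string. We fix a string through each vertex, in a periodic way.

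Let $\gamma$ be the string through $v$. Put $g(e)=1$ if the origin of $e$ is above $\gamma$, and $g(e)=-1$ otherwise. Then
\begin{equation}\label{eq:gauge}
gKg=K-2\cJ_\gamma .
\end{equation}
On the terminals that cross $\gamma$, the matrix $Q=-g\cJ$ satisfies $Q=Q^T=Q^{-1}$.

A periodic matrix $w$ on these terminals has the symbol $w(\theta)=\sum_l w(e+(l,0),e')e^{il\theta}$, where $e$ and $e'$ cross the part of $\gamma$ between $v$ and $v+(1,0)$. We write $\Psi_\gamma$ for the restriction of a function to this finite set. For $t\neq0$ the \emph{symbol of the string} is
\[
\varphi(\theta)=Q\,\Gamma(\theta).
\]
Note that $\Gamma(-\theta)^T=-\Gamma(\theta)$.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item[\rm(a)] $\varphi^2=I$.
\item[\rm(b)] Let $K\Psi=0$ and $\Psi(e+(1,0))=e^{-i\theta}\Psi(e)$ with $\theta$ real. Then $\varphi(\theta)Q\Psi_\gamma=Q\Psi_\gamma$ if $\Psi$ decays upwards, and $\varphi(\theta)Q\Psi_\gamma=-Q\Psi_\gamma$ if $\Psi$ decays downwards.
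\item[\rm(c)] $U_\gamma^TQU_\gamma=\sz$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:gauge}, $KgK^{-1}=g(I-2\cJ_\gamma K^{-1})$. This involution preserves the functions supported on the terminals of $\gamma$, and acts on them as $Q\Gamma$. This gives (a).

In (b), let $\Psi'=\frac12(1\pm g)\Psi$, with the sign that makes it bounded. Then $g\Psi'=\pm\Psi'$, and $K\Psi'=\mp g\cJ_\gamma\Psi$ by \eqref{eq:gauge}. So $Q\Psi_\gamma$ is multiplied by $\pm1$ under $KgK^{-1}$.

For (c), the coefficient of $\eta$ in \eqref{eq:K1} gives
\[
\sz=\sum_{e\bmod\Z^2}\ \sum_{e'}U(e)^TK(e,e')\big(y(e')-y(e)\big)U(e'),
\]
where $y$ is the vertical index of the fundamental domain. Since $KU=0$, the sum does not change if we add a periodic function to $y$. So we may replace $y(e')-y(e)$ by the sum of $\frac12(g(e')-g(e))$ over all vertical translates of $\gamma$. The result is $U_\gamma^T(-g\cJ)U_\gamma$.
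\end{proof}

\subsection{Block Toeplitz determinants}

For a matrix function $w=\sum w_lz^l$ of $z=e^{i\theta}$, let $T(w)=(w_{l-l'})_{l,l'\ge0}$ and $H(w)=(w_{l+l'+1})_{l,l'\ge0}$. Let $T_\ell(w)$ be the section of $T(w)$ with $\ell$ block rows and columns, and put $\tilde w(z)=w(1/z)$. We use the following standard facts for smooth invertible symbols \cite{BS,WiH}.
\begin{itemize}
\item $T(ww')=T(w)T(w')+H(w)H(\tilde w')$.
\item $T(w)$ is invertible if and only if $w=Y_-Y_+$, with $Y_+$ analytic and invertible for $|z|<1$, $Y_-$ analytic and invertible for $1<|z|\le\infty$, and both smooth and invertible up to the circle. We call this a \emph{factorization}.
\item If $T(w)$ and $T(w^{-1})$ are invertible, then $T_\ell(w)^{-1}\to T(w)^{-1}$ strongly.
\item (Szeg\H{o}--Widom) If $\det w$ is constant, then
\[
\det T_\ell(w)/(\det w)^\ell\to E(w):=\det\big(T(w)T(w^{-1})\big).
\]
\end{itemize}

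Suppose that the strings $\gamma_j$ through $v_1,\dots,v_n$ are disjoint. Let $\Gamma(\theta)$ be the symbol of $\Gamma$ on their union, and put $\Phi=(Q_1\oplus\dots\oplus Q_n)\Gamma(\theta)$. Its diagonal blocks are the symbols $\varphi_j$ of the strings.

\begin{proposition}\label{prop:four}
For $t\ne0$ we have $\av{\sigma_{v_1}\cdots\sigma_{v_n}}^4=E(\Phi)$.
\end{proposition}

\begin{proof}
The proof of Lemma~\ref{lem:alg}(a), with $g$ changing sign across each string, shows that $\det\Gamma(\theta)=\pm1$. The sign is $+$, since $\Gamma(0)$ is real and antisymmetric. By \eqref{eq:Gamma},
\[
\det T_\ell(\Gamma)=\Big\langle\prod_j\sigma_{v_j}\sigma_{v_j+(\ell,0)}\Big\rangle^2 .
\]
Let $\ell\to\infty$, and use mixing and $E(\Gamma)=E(\Phi)$.
\end{proof}

\begin{lemma}\label{lem:bounded}
For $t>0$ the operator $T(\varphi)$ is invertible, and each entry of $T(\varphi)^{-1}$ stays bounded as $t\to0+$.
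\end{lemma}

\begin{proof}
Invertibility follows from $\det(T(\varphi)^2)=E(\varphi)=\av{\sigma_v}^4>0$.

Let $\cE$ be the part of $\gamma$ from $v$ to $v_\ell=v+(\ell,0)$. Then $T_\ell(\varphi)^{-1}$ is the restriction to $\cE$ of $(I+2\cJ_\cE(K-2\cJ_\cE)^{-1})g$. We compute it first in finite volume. Up to diagonal factors of modulus one, $K-2\cJ_\cE$ is the matrix $K$ for the weights with reversed sign across $\cE$. The second formula in \eqref{eq:CCK} is an algebraic identity, so it applies to these weights.

Fix a curve from $e'$ to $e$. By Whitney's formula for the winding of a closed curve, $\operatorname{sign}(\mathsf p)$ is a constant times $(-1)^j$, where $j$ counts the crossings of $\mathsf p$ with this curve. This is the order-disorder representation of \cite{KC}, see \cite[Section 3]{CCK}. Write $\mathsf p$ as the symmetric difference of an even subgraph and a fixed path. We obtain
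\[
(K-2\cJ_\cE)^{-1}(e,e')=\av{\sigma_v\sigma_{v_\ell}\mathcal O}/\av{\sigma_v\sigma_{v_\ell}},
\]
where $\mathcal O$ is an even function of the spins in a fixed finite set. It is bounded uniformly in small $t$, and it is independent of the volume and of $\ell$ once these are large.

Let the volume and then $\ell$ tend to infinity. The ratio tends to $\av{\sigma_v\mathcal O}/\av{\sigma_v}$. Now $\sigma_v\mathcal O$ is a linear combination of products of an odd number of spins. In the random cluster representation, such a product contributes only if one of its vertices is connected to the boundary. So its expectation is at most the sum of the $\av{\sigma_{v'}}$ over its vertices. Finally, $\av{\sigma_{v'}}\le\av{\sigma_v}/\av{\sigma_v\sigma_{v'}}\le C\av{\sigma_v}$ by the Griffiths inequalities.
\end{proof}

\section{A comparison formula for Szeg\H{o}--Widom constants}\label{sec:comp}

The formula of this section is an integrated form of Widom's expression for the variation of $\log E$, see \cite{WiH}. Its advantage is that only the reference symbol needs a factorization.

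Let $\mathcal K$ be the algebra of continuous matrix functions on the circle with finite norm $\|w\|_\infty+(\sum_l|l||w_l|^2)^{1/2}$. For $w\in\mathcal K$ the operators $H(w)$ and $H(\tilde w)$ are Hilbert--Schmidt. Let $w(s)$, $0\le s\le1$, be a $C^1$ path of invertible elements of $\mathcal K$ with $w(0)=I$. With a dot for $d/ds$, solve
\[
\dot\cV=-T(w^{-1}\dot w)\cV,\qquad\cV(0)=I .
\]
The derivatives of $T(w)\cV$ and of $\cV^{-1}T(w^{-1})$ each contain a product of two Hankel operators, and so are trace class. We can therefore define
\[
\tau(w)=\det\big(T(w(1))\cV(1)\big),\qquad\tau^*(w)=\det\big(\cV(1)^{-1}T(w(1)^{-1})\big).
\]
Two properties follow from the definition.
\begin{itemize}
\item On sets of paths for which $w$, $w^{-1}$ and $\dot w$ are bounded in $\mathcal K$, both $\tau$ and $\tau^*$ are bounded and Lipschitz for the norm of $C^1([0,1],\mathcal K)$.
\item They are unchanged when the path is composed with a M\"obius automorphism of the disk, since this conjugates all Toeplitz operators by one unitary operator.
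\end{itemize}

\begin{proposition}\label{prop:comp}
Let $S$ be a smooth symbol with $S^2=I$ and a factorization $S=Z_-Z_+$. Let $u$ be a path as above. Then
\begin{multline}\label{eq:comp}
\frac{E(Su(1))}{E(S)}=\tau(Z_+uZ_+^{-1})\;\tau^*(Z_-^{-1}uZ_-)\\
\times\exp\Big(\int_0^1\frac{ds}{2\pi i}\oint\tr\big[(Z_+^{-1}dZ_++dZ_-\,Z_-^{-1})\,u^{-1}\dot u\big]\Big).
\end{multline}
\end{proposition}

\begin{proof}
Let $\cV$ belong to the path $u$, and put $\upsilon=u^{-1}\dot u$. The left-hand side is the value at $s=1$ of
\[
\det\big(T(S)^{-1}T(Su)\cV\big)\cdot\det\big(\cV^{-1}T(u^{-1}S)T(S)^{-1}\big).
\]
Put $w=Z_+uZ_+^{-1}$. We have $T(S)=T(Z_-)T(Z_+)$ and $T(Su)=T(Z_-)T(w)T(Z_+)$. So the first determinant is $\det(T(w)\cV_+)$ with $\cV_+=T(Z_+)\cV T(Z_+)^{-1}$, and
\[
\dot\cV_+\cV_+^{-1}=-T(Z_+)T(\upsilon Z_+^{-1})=-T(w^{-1}\dot w)+H(Z_+)H(\tilde\upsilon\tilde Z_+^{-1}).
\]
The last term has trace $\frac1{2\pi i}\oint\tr(Z_+^{-1}dZ_+\,\upsilon)$. By Liouville's formula, the first determinant is $\tau(w)$ times the exponential of the $s$-integral of this trace.

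Next put $w=Z_-^{-1}uZ_-$, so that $u^{-1}S=Z_-w^{-1}Z_+$. The second determinant is $\det(\cV_-^{-1}T(w^{-1}))$ with $\cV_-=T(Z_-)^{-1}\cV T(Z_-)$, and
\[
\dot\cV_-\cV_-^{-1}=-T(w^{-1}\dot w)+H(Z_-^{-1}\upsilon)H(\tilde Z_-).
\]
The last term has trace $-\frac1{2\pi i}\oint\tr(dZ_-\,Z_-^{-1}\upsilon)$, and \eqref{eq:comp} follows.
\end{proof}

Since $H(I)=0$, the factors $\tau$ and $\tau^*$ do not contribute to first order at the start of a path. Hence, for a smooth family of involutions $S=Y_-Y_+$ and a derivative $\partial$ in a parameter,
\begin{equation}\label{eq:var}
\partial\log E(S)=\frac1{2\pi i}\oint\tr\big[(Y_+^{-1}dY_++dY_-\,Y_-^{-1})\,S\,\partial S\big].
\end{equation}

\section{Analysis of the RH problem}\label{sec:RH}

We use the coordinate $\zeta=2\tan(\theta/2)$. It is a M\"obius function of $z$ that maps the unit disk to the upper half-plane. A prime on a matrix function now denotes $d/d\zeta$.

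\subsection{The symbol near the branch points}

By Proposition~\ref{prop:node} and Weierstrass preparation, near the origin $P$ is a nonvanishing analytic function times $(\eta-\alpha)^2+\Delta$. Here $\alpha=\lambda\theta+O_2$ and $\Delta=\nu^2\theta^2+\mu^2t^2+O_3$ are real analytic in $(\theta,t)$, and $\Delta$ is even in $\theta$. A second preparation, in the variable $\zeta^2$, gives
\[
\Delta=\nu^2\big(\zeta^2+m(t)^2\big)(1+O_1),\qquad m(t)=\frac\mu\nu\,t+O(t^2),
\]
with $m$ real analytic. We put
\[
a=m+i\zeta,\qquad b=m-i\zeta,\qquad\omega=\sqrt{ab},\qquad
\varphi^0=\frac1\omega\begin{pmatrix}0&a\\b&0\end{pmatrix},
\]
where $\omega>0$ for real $(\zeta,t)\ne0$.

\begin{lemma}\label{lem:res}
Let $\gamma,\gamma'$ be fixed strings and let $(x,y)\in\Z^2$ with $\pm y\ge0$. For small real $\theta$ and $t\ne0$, the block of $2K^{-1}$ between $\gamma+(x,y)$ and $\gamma'$ has the symbol
\begin{equation}\label{eq:res}
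W_\pm\exp\big(-i\theta x-i\alpha y-\sqrt\Delta\,|y|\big)+\text{remainder}.
\end{equation}
Here $W_\pm=\pm W_0+W_1/\omega$, with $W_0,W_1$ analytic at $(\zeta,t)=0$ and independent of $(x,y)$, and
\begin{equation}\label{eq:W}
W_\pm=U_\gamma(\pm I+\varphi^0)\,\sz U_{\gamma'}^T\pm O_1+O_2/\omega .
\end{equation}
The remainder is analytic at $(\zeta,t)=0$. It and its $\theta$-derivative are $O((1+|x|)e^{-c_0|y|})$. For real $\theta$ away from $0$, the whole symbol is analytic at $t=0$ and satisfies these bounds.
\end{lemma}

\begin{proof}
The symbol is $\pi^{-1}e^{-i\theta x}\int_{-\pi}^\pi K(k,t)^{-1}e^{-i\eta y}d\eta$, where the entries of $K(k,t)^{-1}$ are extended quasi-periodically to all terminals. Move the contour to $\operatorname{Im}\eta=\mp c_0$. The new integral is the remainder. If $\theta$ is away from $0$ we cross no pole, and otherwise we cross only $\eta_\pm=\alpha\mp i\sqrt\Delta$.

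Near the origin $K^{-1}=\mathcal N/((\eta-\alpha)^2+\Delta)$, where $\mathcal N=U(\adj K_1)U^T+O_2$ by Proposition~\ref{prop:node}. So $W_\pm=\mathcal N(\theta,\eta_\pm,t)/\sqrt\Delta$. Splitting the numerator into its even and odd parts in $\sqrt\Delta$ gives $W_1$ and $W_0$, and \eqref{eq:K1} gives \eqref{eq:W}.
\end{proof}

\begin{proposition}\label{prop:normal}
There are invertible matrix functions $\cC$ and $B$, analytic at $(\zeta,t)=0$, such that
\begin{equation}\label{eq:normal}
\varphi=\cC\,(\varphi^0\oplus B)\,\cC^{-1}.
\end{equation}
The first two columns of $\cC_0=\cC(0,0)$ are those of $QU_\gamma$, and the others lie in $\ker U_\gamma^T$. The matrix $q(\zeta)=\cC(-\zeta)^TQ\,\cC(\zeta)$ is block diagonal for the splitting in \eqref{eq:normal}.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:res} with $\gamma'=\gamma$ and $x=y=0$. Then $\varphi=A+N/\omega$ and $QW_\pm=\pm\Pi+N/\omega$, with $A$, $N$, $\Pi$ analytic. The columns of $\mathcal N(\theta,\eta_\pm,t)$ solve $K\Psi=0$, and they decay upwards for $\eta_+$ and downwards for $\eta_-$. Lemma~\ref{lem:alg} thus gives
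\[
(A+N/\omega)(\pm\Pi+N/\omega)=\Pi\pm N/\omega,\qquad(A+N/\omega)^2=I .
\]
As $\omega$ is not meromorphic at the origin, we may separate even and odd powers of $\omega$. We find
\[
AN=NA=0,\qquad N^2=ab\,\Pi,\qquad N\Pi=N .
\]
Hence $\Pi$ is a projection that commutes with $\varphi$. We have $\varphi=N/\omega$ on its range and $\varphi=A$ on its kernel. By \eqref{eq:W} and Lemma~\ref{lem:alg}(c), $\Pi(0,0)=QU_\gamma\sz U_\gamma^T$ has rank two, and in the frame $\Pi QU_\gamma$ of the range,
\[
N=\begin{pmatrix}0&a\\b&0\end{pmatrix}+O_2 .
\]

We use $(a,b)$ as local coordinates. On the line $a=0$ the matrix $N/b$ is analytic and its square is zero. Let $\mathbf e_2$ be its first column, extended independently of $a$. Then $N\mathbf e_2$ vanishes for $a=0$, so $\mathbf e_1=N\mathbf e_2/a$ is analytic, and $N\mathbf e_1=b\,\mathbf e_2$. At the origin $\mathbf e_1,\mathbf e_2$ are the coordinate vectors. We complete them by an analytic frame of $\ker\Pi$ to obtain $\cC$.

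Finally, the antisymmetry of $\Gamma$ gives $N(-\zeta)^TQ=-QN(\zeta)$. Thus $\Pi(-\zeta)^TQ=Q\Pi(\zeta)$, and $q$ is block diagonal.
\end{proof}

We fix a disk $\mathbb D=\{|\zeta|<\rho_0\}$, $\rho_0<1$, such that $\cC$ and $B$ are analytic and invertible on a neighborhood of its closure for small $t$.

\subsection{First transformation $\varphi\mapsto S$}

For $t<0$ we have $E(\varphi)=0$, and $\varphi$ has no factorization. We therefore modify it near $\zeta=0$. Let $\delta>0$ be small, let $-1\le r\le1$, and determine $t$ by $m(t)=r\delta$. Put $p=\zeta/\delta$.

Fix, once and for all, a smooth real function $\chi_0$ that is $0$ for $|p|\le1$ and $1$ for $|p|\ge2$. Define
\[
f(p,r)=\frac{1+ip}{\sqrt{1+p^2}}\,e^{\vartheta(p,r)},\qquad
\vartheta(p,r)=i\chi_0(p)\Big(\arctan\frac1p-\arctan\frac rp\Big).
\]
Then $f=a/\omega$ if $|p|\ge2$ or if $r=1$. We set
\[
S=\cC\left(\begin{pmatrix}0&f\\1/f&0\end{pmatrix}\oplus B\right)\cC^{-1}\quad\text{on }\R\cap\mathbb D,\qquad S=\varphi\quad\text{elsewhere}.
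\]
This is a smooth involution that depends smoothly on $(\delta,r)$. It equals $\varphi$ when $r=1$.

The function $\vartheta$ is analytic at infinity and vanishes there. By a Cauchy integral, $\vartheta=\vartheta_--\vartheta_+$, with $\vartheta_\pm$ analytic for $\pm\operatorname{Im}p>0$ and smooth up to the real line. Both functions extend analytically to $|p|>2$ and are $O(1/p)$. Put
\[
f_\pm=(1\mp ip)^{1/2}e^{\vartheta_\pm},\qquad D_\pm=\diag(f_\pm,1/f_\pm)\oplus I,
\]
\[
\Lambda=\diag(\delta^{1/2},\delta^{-1/2})\oplus I,\qquad\Theta=\sx\oplus B .
\]
Since $f=f_-/f_+$ and $\Lambda\Theta\Lambda=\Theta$, we have the exact local factorization
\begin{equation}\label{eq:local}
S=(\cC D_-\Lambda\Theta)\,(\Lambda D_+\cC^{-1})\qquad\text{on }\R\cap\mathbb D .
\end{equation}

\subsection{Second transformation $Y\mapsto R$}

By \eqref{eq:local}, any factorization $S=Y_-Y_+$ has the form
\begin{equation}\label{eq:YR}
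Y_+=R\,\Lambda D_+\cC^{-1},\qquad Y_-=\cC D_-\Lambda\Theta\,R^{-1}
\end{equation}
in the upper and lower halves of $\mathbb D$, with $R$ analytic and invertible in all of $\mathbb D$. Finding a factorization is thus equivalent to the following RH problem.
\begin{itemize}
\item $R$ is analytic and invertible in $\mathbb D$, and $Y_\pm$ are analytic and invertible in the upper and lower parts of the complement of $\mathbb D$ on the sphere.
\item $Y_-Y_+=\varphi$ on the extended real line outside $\mathbb D$.
\item The relations \eqref{eq:YR} hold on the two halves of $\partial\mathbb D$.
\end{itemize}

The jumps extend analytically to fixed neighborhoods of the three arcs, and they are consistent where the arcs meet. In other words, they define a holomorphic vector bundle on the sphere, and a solution is a trivialization. It is unique up to a constant matrix. We use two standard consequences of Fredholm theory \cite{FIKN,Mal}.
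\begin{enumerate}
\item[(i)] Solvability persists under small changes of the jumps, and the normalized solution changes by at most a constant times the size of the perturbation.
\item[(ii)] If the jumps are holomorphic in a parameter in a disk, and the problem is solvable for one value, then the normalized solution and its inverse are meromorphic in the parameter.
\end{enumerate}

Near the two semicircles $\delta^{1/2}f_\pm=(\mp i\zeta)^{1/2}+O(\delta)$. So the jumps are within $O(\delta)$ of limits that do not depend on $r$. We call the limiting problem the \emph{critical problem}.

\begin{proposition}\label{prop:RH}
For small $\delta$ and all $r\in[-1,1]$ the RH problem has a solution with $R(0)=I$. The functions $R^{\pm1}$ in $\mathbb D$, and $Y_+^{\pm1}$, $Y_-^{\pm1}$ outside $\mathbb D$, are uniformly bounded together with their derivatives. Moreover,
\begin{equation}\label{eq:R12}
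R'_{12}(0)=O(\delta).
\end{equation}
\end{proposition}

\begin{proof}
By (i) it suffices to show that the critical problem is solvable, and that its solution has $R'_{12}(0)=0$. We approach it along $r=1$. Then $t>0$, $S=\varphi$, $\delta^{1/2}f_+=b^{1/2}$ and $\delta^{1/2}f_-=a^{1/2}$. So the jumps are holomorphic in $t$ in a complex neighborhood of $0$.

\emph{Solvability.} By Lemma~\ref{lem:bounded} the problem is solvable for $t>0$. Normalize for the moment by $Y_-=I$ at $z=\infty$. By (ii) the triple $(Y_+^{-1},Y_-,R^{-1})$ is meromorphic in $t$.

Suppose it has a pole at $t=0$. The three components of its leading coefficient are related by invertible jumps, so none of them vanishes identically. Hence some Taylor coefficient of $Y_+^{-1}$ at $z=0$ is unbounded as $t\to0+$. But these coefficients form the first block column of $T(\varphi)^{-1}=T(Y_+^{-1})T(Y_-^{-1})$. This contradicts Lemma~\ref{lem:bounded}.

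The triple is therefore holomorphic at $t=0$. By the normalization and the jumps, none of its three determinants vanishes identically at $t=0$. By Hurwitz's theorem they vanish nowhere, and the critical problem is solvable.

\emph{The entry $R'_{12}(0)$.} Now normalize by $R(0)=I$, and let $t>0$. We have two factorizations
\[
\Gamma(\zeta)=QY_-(\zeta)\cdot Y_+(\zeta)=-Y_+(-\zeta)^T\cdot\big(QY_-(-\zeta)\big)^T .
\]
By uniqueness, $QY_-(\zeta)=Y_+(-\zeta)^T\Omega$ with a constant matrix $\Omega$. It is antisymmetric because $\Gamma(-\zeta)^T=-\Gamma(\zeta)$, and it has an invertible limit as $t\to0$. Inserting \eqref{eq:YR} gives
\[
\Xi(\zeta):=R(-\zeta)^T\Omega R(\zeta)=(D_-\Lambda)^{-1}\,q(\zeta)\,D_-\Lambda\,\Theta .
\]
So $\Omega=\Xi(0)$ is block diagonal, $\Xi_{11}=q_{12}/a$ and $\Xi_{22}=a\,q_{21}$. Since $q_{21}(\zeta)=q_{12}(-\zeta)$, we get
\[
\Xi_{22}(\zeta)=(\zeta^2+m^2)\,\Xi_{11}(-\zeta).
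\]
In the limit $t\to0$ this shows that $\Xi_{22}'(0)=0$. On the other hand, $\Xi'(0)=\Omega R'(0)+(\Omega R'(0))^T$, so that $\Xi'_{22}(0)=2\Omega_{21}R'_{12}(0)$. As $\Omega_{21}\ne0$, the claim follows.
\end{proof}

\subsection{The constant $E(S)$}

The next result explains why the same $c(v)$ appears on both sides of $\beta_c$.

\begin{proposition}\label{prop:ES}
There are a function $\kappa$ on $[-1,1]$, independent of the model and with $\kappa(1)=0$, and a constant $C_v>0$, such that
\[
E(S)=C_v\,e^{\kappa(r)}\,\delta^{1/2}\big(1+O(\delta^{1/2})\big).
\]
\end{proposition}

\begin{proof}
We use \eqref{eq:var} with $\partial=\delta\partial_\delta$ or $\partial=\partial_r$, taken at fixed $\zeta$. In both cases $\partial t=O(\delta)$, so the integral outside $\mathbb D$ is $O(\delta)$. In $\mathbb D$ put $\rho=|\zeta|+\delta$. Then $\partial f/f=O(\delta/\rho)$, and
\[
\cC^{-1}(S\,\partial S)\,\cC=-(\partial f/f)\,\sz\oplus0+O(\delta).
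\]
The entries of $\Lambda D_\pm$ have orders $\rho^{1/2}$, $\rho^{-1/2}$ and $1$. When we differentiate \eqref{eq:YR}, the only entry of $R^{-1}R'$ that gets multiplied by a factor of order $\rho^{-1}$ is the $(1,2)$ entry. It is $O(\rho)$ by \eqref{eq:R12}. Hence
\[
\cC^{-1}\big(Y_+^{-1}Y_+'+Y_-'Y_-^{-1}\big)\cC=\partial_\zeta\log(f_+f_-)\,\sz\oplus0+O(\rho^{-1/2}),
\]
and the main term is $O(1/\rho)$. As $\int\delta\rho^{-3/2}d\zeta=O(\delta^{1/2})$, we obtain
\[
\partial\log E(S)=-\frac1{\pi i}\int_\R\partial_p\log(f_+f_-)\,\frac{\partial f}f\,dp+O(\delta^{1/2}).
\]
For $r=1$ and $\partial=\delta\partial_\delta$ the main term is $\frac1\pi\int_\R p^2(1+p^2)^{-2}dp=\frac12$. Integration in $\delta$ proves the case $r=1$, where $E(S)=\av{\sigma_v}^4>0$. For $\partial=\partial_r$ the main term depends on $r$ only, and we integrate from $r=1$.
\end{proof}

We define $c(v)=(C_v\sqrt{\mu/\nu})^{1/4}$. The case $r=1$ says that $\av{\sigma_v}_{\beta_c+t}\sim c(v)t^{1/8}$. So $c(v)$ does not depend on the choice of strings or on the basis of $\Z^2$.

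\section{Asymptotic analysis}\label{sec:asymp}

\subsection{Preliminaries}

In Sections 6.1--6.3 we take $\delta=|m(t)|$ and $r=\sgn t$. For $C^1$ matrix functions on the circle we use the norms
\[
\|w\|_j=\sup_{|\theta|\le\pi}\big(1+|\theta|/\delta\big)^j\big(|w|+\delta|\partial_\theta w|\big).
\]
They satisfy $\|w_1w_2\|_{j+j'}\le\|w_1\|_j\|w_2\|_{j'}$. By the Cauchy--Schwarz inequality, $\sum|l||w_l|^2\le\|w\|_{L^2}\|\partial_\theta w\|_{L^2}$. Thus
\begin{equation}\label{eq:Krein}
\|w\|_{\mathcal K}\le C\|w\|_1\qquad\text{uniformly in }\delta .
\end{equation}
A function of $p\in\R$ is regarded as a function on the circle through $p=\zeta/\delta$. A Schwartz function then has all these norms bounded uniformly in $\delta$. If a family is bounded in $\|\cdot\|_{j+1}$ and tends to zero in $C^1$ on compact sets of $p$, then it tends to zero in $\|\cdot\|_j$.

We rescale the factors of $S$ by putting
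\[
Z_+=\Lambda^{-1}Y_+\cC_0,\qquad Z_-=\cC_0^{-1}Y_-\Lambda,\qquad\text{so that}\qquad Z_-Z_+=\cC_0^{-1}S\,\cC_0 .
\]

\begin{lemma}\label{lem:Z}
The functions $Z_\pm$ and their inverses are bounded in $\|\cdot\|_{-3/2}$. As $\delta\to0$, we have $Z_+\to D_+$ and $Z_-\to D_-(\sx\oplus B(0,0))$ in $C^1$ on compact sets of $p$.
\end{lemma}

\begin{proof}
Outside $\mathbb D$ these functions and their $\theta$-derivatives are $O(\delta^{-1/2})$, which suffices. In $\mathbb D$, with $\widehat R=\Lambda^{-1}R\Lambda$,
\[
Z_+=\widehat R\,D_+\,\cC^{-1}\cC_0,\qquad Z_-=\cC_0^{-1}\cC\,D_-\Theta\,\widehat R^{-1}.
\]
We have $\widehat R(0)=I$. By \eqref{eq:R12}, $\partial_p\widehat R_{12}=R'_{12}(\delta p)=O(\delta(1+|p|))$, and the other entries of $\partial_p\widehat R$ are $O(\delta^{1/2})$. The same holds for $\widehat R^{-1}$. So $\widehat R^{\pm1}=O(1+|p|)$ in $\mathbb D$, and $\widehat R^{\pm1}\to I$ locally in $C^1$. It remains to note that $D_\pm$, their inverses, and the $p$-derivatives of these are $O((1+|p|)^{1/2})$.
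\end{proof}

\subsection{Spin correlations: proof of Theorem \ref{thm:spin}}\label{sec:pfspin}

\begin{proof}
By passing to subsequences, we may assume that $v_j$ is the translate of a fixed vertex by $(x_j,y_j)\in\Z^2$. By \eqref{eq:hess} there is an orthogonal matrix $O$, depending on the basis of $\Z^2$, such that
\[
\delta\,(x_j+\lambda y_j,\ \nu y_j)\to O\xi_j=:(\hat x_j,\hat y_j).
\]
We choose the basis so that the $\hat y_j$ are distinct. This only excludes finitely many directions for the first basis vector. The strings are then disjoint for small $\delta$.

We now write $S$, $Z_\pm$ and $\cC_0$ for the direct sums over the $n$ strings, and we put $u_\delta=\cC_0^{-1}S\Phi\,\cC_0$. By Propositions~\ref{prop:four} and \ref{prop:ES}, the fourth power of the left-hand side of \eqref{eq:main} is
\begin{equation}\label{eq:ratio}
e^{n\kappa(\pm1)}\,\frac{E(Z_-Z_+u_\delta)}{E(Z_-Z_+)}\,(1+o(1)).
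\end{equation}
We show that this has a limit that depends only on the sign of $t$ and on the points $(\hat x_j,\hat y_j)$.

\emph{The limit symbol.} The diagonal blocks of $\Phi-S$ are supported in $|p|\le2$. The other blocks are given by Lemma~\ref{lem:res}, where $\sqrt\Delta\ge c_0\delta(1+|p|)$. So $\|u_\delta-I\|_7$ is bounded.

For each string we have $\cC_0^{-1}QU_\gamma=\binom I0$ and $\sz U_\gamma^T\cC_0=(I\ \ 0)$, by Proposition~\ref{prop:normal} and Lemma~\ref{lem:alg}(c). Order the coordinates so that the first two of each string come first. Then \eqref{eq:res} and \eqref{eq:W} show that $u_\delta\to u^\infty\oplus I$ locally in $C^1$. The $2\times2$ blocks of $u^\infty$ are
\[
u^\infty_{jl}(p)=\begin{pmatrix}0&f\\1/f&0\end{pmatrix}\big(\sgn(\hat y_j-\hat y_l)I+\varphi^0\big)\,
e^{-ip(\hat x_j-\hat x_l)-\sqrt{1+p^2}\,|\hat y_j-\hat y_l|},
\]
where $\sgn0=0$ and
\[
\varphi^0=\frac1{\sqrt{1+p^2}}\begin{pmatrix}0&r+ip\\r-ip&0\end{pmatrix}.
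\]
It follows that
\begin{equation}\label{eq:uconv}
\|u_\delta-u^\infty\oplus I\|_6\to0 .
\end{equation}
Nothing in $u^\infty$ depends on the model, and $u^\infty-I$ is a Schwartz function.

\emph{A path to the identity.} Remove the first factor from each block $u^\infty_{jl}$. The resulting matrix is triangular on each of the two eigenspaces of $\varphi^0$, and has determinant $(-1)^n$. So $\det u^\infty=1$. Since $SL_{2n}(\mathbb C)$ is simply connected, there is a smooth path $u^\infty(s)$ of invertible functions from $I$ to $u^\infty$, with $u^\infty(s)-I$ in the Schwartz class. We choose it independently of the model. By \eqref{eq:uconv},
\begin{equation}\label{eq:path}
u(s)=u^\infty(s)\oplus I+s\,(u_\delta-u^\infty\oplus I)
\end{equation}
is a path of invertible symbols from $I$ to $u_\delta$ when $\delta$ is small.

We apply Proposition~\ref{prop:comp} to this path. By Lemma~\ref{lem:Z}, the differences
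\[
Z_+uZ_+^{-1}-(D_+u^\infty(s)D_+^{-1})\oplus I,\qquad
Z_-^{-1}uZ_--(\sx D_-^{-1}u^\infty(s)D_-\sx)\oplus I
\]
are bounded in $\|\cdot\|_3$ and tend to zero locally in $C^1$. Here $D_\pm$ and $\sx$ act on each $2\times2$ block. The same is true of their $s$-derivatives, uniformly in $s$. By \eqref{eq:Krein} they tend to zero in $C^1([0,1],\mathcal K)$.

The two subtracted paths depend on $\delta$ only through a M\"obius automorphism of the disk. So their values of $\tau$ and $\tau^*$ are independent of $\delta$ and of the model. The integrand in the exponent of \eqref{eq:comp} is $O(\delta^{-1}(1+|\theta|/\delta)^{-3})\,d\theta$. By dominated convergence the integral has a limit, which involves only $f_\pm$ and $u^\infty(s)$. Hence \eqref{eq:ratio} converges as claimed. Correlations are nonnegative, so the left-hand side of \eqref{eq:main} tends to $F^0(O\xi_1,\dots,O\xi_n)$. Here $F^0$ is a model independent, translation invariant function of points with distinct second coordinates.

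\emph{Invariance.} Apply this result to the square lattice, with $L=4I$. The limit in \eqref{eq:main} exists for all distinct $\xi_j$, and we call it $F_n^\pm$. It is continuous, because it is attained along every approximating sequence.

The standard basis gives $F_n^\pm=F^0$ wherever $F^0$ is defined. The other bases give $F_n^\pm=F^0\circ O$ on a dense set of configurations, for a dense set of $O$ in the orthogonal group. By continuity $F_n^\pm$ is invariant under all isometries. For a general model we conclude that $F^0(O\xi_1,\dots,O\xi_n)=F_n^\pm(\xi_1,\dots,\xi_n)$.
\end{proof}

\subsection{Susceptibility: proof of Theorem \ref{thm:chi}}\label{sec:pfchi}

We need a bound that is uniform in the distance.

\begin{lemma}\label{lem:decay}
For all small $t\ne0$ and all vertices $v,v'$,
\[
0\le\av{\sigma_v;\sigma_{v'}}_{\beta_c+t}\le C\,(1+|v-v'|)^{-1/4}\,e^{-c_0|t||v-v'|}.
\]
\end{lemma}

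\begin{proof}
Put $d=|t||v-v'|$, and first let $d\ge d_0$ for a large constant $d_0$. After exchanging the coordinates if necessary, the vertical distance between $v$ and $v'$ is at least the horizontal one. Lemma~\ref{lem:res} then gives $\|\Phi-\varphi_1\oplus\varphi_2\|_6\le Ce^{-c_0d}$.

Construct the path \eqref{eq:path} for $\varphi_1\oplus\varphi_2$ in place of $\Phi$. Its limit $u^\infty$ is block diagonal, again with determinant one, and the path does not depend on $d$. Adding $s\,\cC_0^{-1}S(\Phi-\varphi_1\oplus\varphi_2)\cC_0$ gives a path for $\Phi$, which is invertible if $d_0$ is large. By \eqref{eq:comp}, Lemma~\ref{lem:Z} and the Lipschitz property of $\tau$ and $\tau^*$,
\[
\av{\sigma_v\sigma_{v'}}^4-\av{\sigma_v}^4\av{\sigma_{v'}}^4=E(\Phi)-E(\varphi_1\oplus\varphi_2)\le C|E(S)|\,e^{-c_0d}\le C|t|\,e^{-c_0d}.
\]
The left-hand side is at least $\av{\sigma_v;\sigma_{v'}}^4$. This proves the lemma for $d\ge d_0$.

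For $d\le d_0$ we may assume that $|v-v'|$ is large. We increase $t$ to $d_0/|v-v'|$, which increases $\av{\sigma_v\sigma_{v'}}$. Theorem~\ref{thm:spin} bounds the result by $C|v-v'|^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chi}]
Write
\[
|t|^{7/4}\chi=\sum_{v\in V/\Z^2}t^2\sum_{v'\in V}|t|^{-1/4}\av{\sigma_v;\sigma_{v'}} .
\]
For $v'$ in a fixed orbit, this is a Riemann sum in $\xi=|t|L(v'-v)$ with cells of area $t^2|\det L|$. The summand converges by Theorem~\ref{thm:spin}, and it is dominated by Lemma~\ref{lem:decay}. The integrals $I^\pm$ are finite by the same bound, and they are positive by \eqref{eq:PIII}.
\end{proof}

\subsection{Equation of state: proof of Theorem \ref{thm:eos}}\label{sec:pfeos}

As in \cite{CGN}, we introduce the field by tilting the zero field state. We use two correlation inequalities.
\begin{itemize}
\item The GHS inequality \cite{GHS}: for nonnegative, site dependent fields, $\av{\sigma_v;\sigma_{v'}}$ is nonincreasing in each field.
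\item Newman's Gaussian inequality \cite{Ne}: in zero field, $\av{\sigma_{v_1}\cdots\sigma_{v_{2k}}}$ is at most the sum over all pairings of the products of two-point functions.
\end{itemize}
The second one applies to the plus state if we regard the boundary as one extra spin. For an odd product we include that spin in the pairing.

The following lemma will connect the two signs of $t$.

\begin{lemma}\label{lem:dup}
Consider a finite ferromagnet in zero field. Let $X=\sum_vx_v\sigma_v$ with $x_v\ge0$, and let $\beta\ge\beta'\geq 0$. Then, with $C_k$ depending only on $k$,
\[
\av{X^{2k}}_\beta-\av{X^{2k}}_{\beta'}\le C_k\big(\av{X^2}_\beta-\av{X^2}_{\beta'}\big)^{1/2}\av{X^{4k-2}}_\beta^{1/2}.
\]
\end{lemma}

\begin{proof}
We use Ginibre's duplication. Let $\sigma,\sigma'$ be independent samples at $\beta,\beta'$, and put $\varsigma_v=\sigma_v\sigma'_v$. Given $\varsigma$, the configuration $\sigma$ is a ferromagnet with couplings $(\beta+\beta'\varsigma_v\varsigma_{v'})J_{vv'}\ge0$. Write $\av{\cdot}_\varsigma$ for its expectation, and put
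\[
\mathcal A=\av{X^2}_\varsigma,\qquad
\mathcal B=\sum_{v,v'}x_vx_{v'}(1-\varsigma_v\varsigma_{v'})\av{\sigma_v\sigma_{v'}}_\varsigma .
\]
Then $0\le\mathcal B\le2\mathcal A$ and $\mathbb E\mathcal B=\av{X^2}_\beta-\av{X^2}_{\beta'}$. The left-hand side of the lemma is
\[
\sum x_{v_1}\cdots x_{v_{2k}}\,\mathbb E\big[(1-\varsigma_{v_1}\cdots\varsigma_{v_{2k}})\av{\sigma_{v_1}\cdots\sigma_{v_{2k}}}_\varsigma\big].
\]
Apply the Gaussian inequality. For each pairing, $1-\varsigma_{v_1}\cdots\varsigma_{v_{2k}}$ is at most the sum of $1-\varsigma_v\varsigma_{v'}$ over its pairs. This gives the bound $k(2k-1)!!\,\mathbb E[\mathcal B\mathcal A^{k-1}]$. Finally, $\mathbb E[\mathcal B\mathcal A^{k-1}]^2\le2\,\mathbb E\mathcal B\cdot\mathbb E\mathcal A^{2k-1}$, and $\mathbb E\mathcal A^{2k-1}\le\av{X^{4k-2}}_\beta$ by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eos}]
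We treat $\varepsilon\to0$ as a free parameter, and write
\[
t=r\varepsilon,\qquad h=\mathsf h\,\frac{|\det L|}{\bar c}\,\varepsilon^{15/8},\qquad
X_\rho=\frac{|\det L|}{\bar c}\,\varepsilon^{15/8}\sum_{v\in V_\rho}\sigma_v,
\]
where $V_\rho=\{v:\varepsilon|Lv|\le\rho\}$ and now $r\in\R$. By periodicity,
\[
\av{X_1}_{\beta,h}=\pi\,\frac{M(\beta,h)}{\bar c\,\varepsilon^{1/8}}\,(1+o(1)).
\]

\emph{Step 1: $(r,\mathsf h)$ has a finite limit with $r\ne0$.} Lemma~\ref{lem:decay} and the bound $\av{\sigma_v}\le C|t|^{1/8}$ give
\[
\av{\sigma_v\sigma_{v'}}\le C|t|^{1/4}+C(1+|v-v'|)^{-1/4}.
\]
By the Gaussian inequality and dominated convergence, the mixed moments of $X_1$ and $X_\rho$ in zero field converge to integrals of $|r|^{n/8}F_n^\pm(|r|\xi_1,\dots,|r|\xi_n)$ over products of disks. The moments of order $n$ are at most $C^n\sqrt{n!}$, uniformly for bounded $r$ and fixed $\rho$. So for $\rho\ge2$ the limit
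\[
\cM_\rho(r,\mathsf h)=\lim\frac{\av{X_1e^{\mathsf hX_\rho}}}{\pi\av{e^{\mathsf hX_\rho}}}
\]
exists and is independent of the model.

The quotient $\av{X_1e^{\mathsf hX_\rho}}/\av{e^{\mathsf hX_\rho}}$ is the mean of $X_1$ when the field $h$ acts only in $V_\rho$. By the GHS inequality, switching on the field outside $V_\rho$ increases this mean by at most
\[
h\sum_{v\notin V_\rho}\av{X_1;\sigma_v}_\beta\le C\,\mathsf h\int_{|\xi|>\rho-2}|\xi|^{-1/4}e^{-c_0|r||\xi|}\,d\xi .
\]
This tends to zero as $\rho\to\infty$, uniformly in $\varepsilon$. Therefore
\begin{equation}\label{eq:Mlim}
\frac{M(\beta,h)}{\bar c\,\varepsilon^{1/8}}\to\cM(r,\mathsf h):=\sup_\rho\cM_\rho(r,\mathsf h).
\end{equation}
The limit is independent of the model and nondecreasing in $r$. It is continuous for $r\ne0$ and $\mathsf h\ge0$, since it is attained along all sequences. It is positive for $\mathsf h>0$, because $F_2^\pm>0$. Rescaling $\varepsilon$ gives
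\begin{equation}\label{eq:hom}
\cM(sr,s^{15/8}\mathsf h)=s^{1/8}\cM(r,\mathsf h),\qquad s>0 .
\end{equation}
We put $\cM(r)=\cM(r,1)$ and $\cM_\rho(r)=\cM_\rho(r,1)$.

\emph{Step 2: $\mathsf h=1$ and $r\to0$.} Since $M$ is nondecreasing in $\beta$, it suffices to prove that $\cM(0+)=\cM(0-)$. This statement does not involve the model, so we check it on the square lattice.

Fix $\rho$, and compare the limiting moments at $r$ and $-r$ as $r\to0+$. The odd moments are $O(r^{1/8})$ by the Gaussian inequality. By \eqref{eq:PIII}, $F_2^-/F_2^+\to1$ at short distances. So the difference of the second moments of $X_\rho$ tends to zero, by dominated convergence. By Lemma~\ref{lem:dup} the same holds for all even moments of $X_\rho$. It then holds for the mixed moments with $X_1$, since each spin correlation is monotone in $\beta$. Thus
\[
\cM_\rho(r)-\cM_\rho(-r)\to0 .
\]

Next we bound $\cM-\cM_\rho$ uniformly for small $r>0$. By the GHS inequality, the field outside $V_\rho$ has its largest effect on $\av{\sigma_v}$ when there is no field inside. This effect is at most the zero field magnetization at $v$ in $V_\rho$ with plus boundary conditions.

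On the square lattice, the magnetization at the center of a disk of radius $\ell$, with plus boundary conditions and $\beta=\beta_c+1/\ell$, is $O(\ell^{-1/8})$. This follows from \cite[Theorem 1]{Pa}, see also \cite[Section 1.2]{CIM}. By monotonicity we get $\cM(r)\le\cM_\rho(r)+C\rho^{-1/8}$ for $0<r\le1/\rho$, with $C$ independent of $\rho$. As $\cM_\rho(-r)\le\cM(-r)$, it follows that $\cM(0+)\le\cM(0-)+C\rho^{-1/8}$. Now let $\rho\to\infty$.

\emph{Step 3: $t/h^{8/15}\to\pm\infty$.} We take $\varepsilon=|t|$, so that $r=\pm1$ and $\mathsf h\to0$. By \eqref{eq:hom} we must show that the ratio of $M/(\bar c|t|^{1/8})$ and $\cM(\pm1,\mathsf h)$ tends to one. For $t>0$ both tend to $\cM(1,0)=1$ by Step 1.

For $t<0$, the GHS and Griffiths inequalities give
\[
M(\beta,h)\le h\,\chi(\beta),\qquad\av{X_1}_{\beta,h}\ge\mathsf h\,\av{X_1X_\rho}/\av{e^{\mathsf hX_\rho}} .
\]
We have $\lim_{\rho\to\infty}\lim_{t\to0-}\av{X_1X_\rho}=\pi I^-$. Together with Theorem~\ref{thm:chi}, these bounds show that $M/(\bar c|t|^{1/8})\sim I^-\mathsf h$. Taking $t\to0$ first in the same bounds gives $\cM(-1,\mathsf h)\sim I^-\mathsf h$.

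Every sequence $(t,h)\to(0,0)$ has a subsequence that is covered by one of the three steps, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGJ} D.D. Betts, A.J. Guttmann and G.S. Joyce, Lattice-lattice scaling and the generalized law of corresponding states, J. Phys. C 4 (1971).

\bibitem{BS} A. B\"ottcher and B. Silbermann, Analysis of Toeplitz Operators, 2nd ed., Springer, 2006.

\bibitem{CGN} F. Camia, C. Garban and C.M. Newman, Planar Ising magnetization field II. Properties of the critical and near-critical scaling limits, Ann. Inst. H. Poincar\'e Probab. Stat. 52 (2016).

\bibitem{Ch} D. Chelkak, Ising model and s-embeddings of planar graphs, arXiv:2006.14559.

\bibitem{CCK} D. Chelkak, D. Cimasoni and A. Kassel, Revisiting the combinatorics of the 2D Ising model, Ann. Inst. H. Poincar\'e D 4 (2017), arXiv:1507.08242.

\bibitem{CIM} D. Chelkak, K. Izyurov and R. Mahfouf, Universality of spin correlations in the Ising model on isoradial graphs, Ann. Probab. 51 (2023), arXiv:2104.12858.

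\bibitem{CD} D. Cimasoni and H. Duminil-Copin, The critical temperature for the Ising model on planar doubly periodic graphs, Electron. J. Probab. 18 (2013), arXiv:1209.0951.

\bibitem{CIK} T. Claeys, A. Its and I. Krasovsky, Emergence of a singularity for Toeplitz determinants and Painlev\'e V, Duke Math. J. 160 (2011).

\bibitem{DZ} P. Deift and X. Zhou, A steepest descent method for oscillatory Riemann--Hilbert problems, Ann. of Math. 137 (1993).

\bibitem{DK} M. Duits and A.B.J. Kuijlaars, The two periodic Aztec diamond and matrix valued orthogonal polynomials, J. Eur. Math. Soc. 23 (2021).

\bibitem{FIKN} A.S. Fokas, A.R. Its, A.A. Kapaev and V.Yu. Novokshenov, Painlev\'e Transcendents: The Riemann--Hilbert Approach, Amer. Math. Soc., 2006.

\bibitem{FV} S. Friedli and Y. Velenik, Statistical Mechanics of Lattice Systems, Cambridge Univ. Press, 2017.

\bibitem{GHS} R.B. Griffiths, C.A. Hurst and S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, J. Math. Phys. 11 (1970).

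\bibitem{Gu} A.J. Guttmann, Susceptibility amplitudes for the two-dimensional Ising model, Phys. Rev. B 9 (1974).

\bibitem{IJK} A.R. Its, B.-Q. Jin and V.E. Korepin, Entanglement in the XY spin chain, J. Phys. A 38 (2005).

\bibitem{KC} L.P. Kadanoff and H. Ceva, Determination of an operator algebra for the two-dimensional Ising model, Phys. Rev. B 3 (1971).

\bibitem{KO} R. Kenyon and A. Okounkov, Planar dimers and Harnack curves, Duke Math. J. 131 (2006).

\bibitem{Li} Z. Li, Critical temperature of periodic Ising models, Comm. Math. Phys. 315 (2012).

\bibitem{Ma1} R. Mahfouf, Universality of Ising spin correlations on critical doubly-periodic graphs, arXiv:2510.25019.

\bibitem{Ma2} R. Mahfouf, From the planar Ising model to quasiconformal mappings, arXiv:2512.20361.

\bibitem{Mal} B. Malgrange, Sur les d\'eformations isomonodromiques I, in: Math\'ematique et Physique, Progr. Math. 37, Birkh\"auser, 1983.

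\bibitem{MDBB} V.V. Mangazeev, M.Yu. Dudalev, V.V. Bazhanov and M.T. Batchelor, Scaling and universality in the 2D Ising model with a magnetic field, arXiv:1002.4234.

\bibitem{MTW} B.M. McCoy, C.A. Tracy and T.T. Wu, Painlev\'e functions of the third kind, J. Math. Phys. 18 (1977).

\bibitem{MR} G. Mikhalkin and H. Rullg{\aa}rd, Amoebas of maximal area, Int. Math. Res. Not. (2001).

\bibitem{MPW} E.W. Montroll, R.B. Potts and J.C. Ward, Correlations and spontaneous magnetization of the two-dimensional Ising model, J. Math. Phys. 4 (1963).

\bibitem{Ne} C.M. Newman, Gaussian correlation inequalities for ferromagnets, Z. Wahrsch. Verw. Gebiete 33 (1975).

\bibitem{PT} J. Palmer and C. Tracy, Two-dimensional Ising correlations: convergence of the scaling limit, Adv. in Appl. Math. 2 (1981).

\bibitem{Pa} S.C. Park, Massive scaling limit of the Ising model: subcritical analysis and isomonodromy, arXiv:1811.06636.

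\bibitem{SMJ} M. Sato, T. Miwa and M. Jimbo, Holonomic quantum fields I--V, Publ. RIMS 14--16 (1978--1980).

\bibitem{WiB} B. Widom, Equation of state in the neighborhood of the critical point, J. Chem. Phys. 43 (1965).

\bibitem{WiH} H. Widom, Asymptotic behavior of block Toeplitz matrices and determinants I, II, Adv. Math. 13 (1974) and 21 (1976).

\bibitem{WMTB} T.T. Wu, B.M. McCoy, C.A. Tracy and E. Barouch, Spin-spin correlation functions for the two-dimensional Ising model: exact theory in the scaling region, Phys. Rev. B 13 (1976).

\end{thebibliography}

\end{document}
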